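# Homotopy does not imply isotopy on closed orientable aspherical 4-manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a compact manifold $M$, let $T(M)$ be the group of isotopy classes of homeomorphisms that are homotopic to the identity, all relative to the boundary. If $M$ is closed and aspherical, $T(M)$ is the kernel of $\pi_0\mathrm{Homeo}(M)\to\mathrm{Out}(\pi_1M)$. We determine whether this group can be trivial, or even finitely generated, for an orientable aspherical 4-manifold.

**Previous results.**

- Budney–Gabai [BG1] and Watanabe [W] showed that $\pi_0\mathrm{Diff}_\partial(S^1\times D^3)$ has infinite rank.
- Budney–Gabai [BG2] showed that $T(M)$ is infinitely generated for closed hyperbolic 4-manifolds. They proved the same for $\pi_{d-4}\mathrm{Homeo}(M)$ when $M$ is hyperbolic of dimension $d\ge5$.
- Niu [N] proved $\dim H_1(T(M);\mathbb Q)=\infty$ for closed oriented 4-manifolds of negative curvature.
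- Lin–Xie–Zhang [LXZ] found abelian subgroups of infinite rank in $T(S^1\times Y^3)$ when $\pi_1Y$ is infinite.
- Cha [C2] proved infinite generation for many non-aspherical 4-manifolds with boundary.

The results for closed manifolds use negative curvature or a product structure. We need neither, nor a smooth structure, nor any hypothesis on the fundamental group.

**Theorem A.** *Let $M$ be a closed, connected, orientable, aspherical topological 4-manifold. There are an embedded $S^1\times D^3\subset M$ and diffeomorphisms of $S^1\times D^3$ rel boundary that generate a subgroup $\mathbb Z^\infty\subset T(M)$. Every group $\Gamma$ with $\mathbb Z^\infty\subset\Gamma\subset T(M)$ satisfies $\dim H_1(\Gamma;\mathbb Q)=\infty$.*

In particular $T(M)$ is never finitely generated. If $M$ is smooth, the embedding can be taken smooth, so the smooth analogue of $T(M)$ is not finitely generated either.

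**Theorem B.** *Let $M$ be a closed, connected, orientable, aspherical topological manifold of dimension $d\ge5$. For a suitable embedding, $\pi_{d-4}\mathrm{Diff}_\partial(S^1\times D^{d-1})\to\pi_{d-4}\mathrm{Homeo}(M)$ has image of infinite rank.*

For even $d\ge6$, this is the first degree in which the source is rationally nonzero [LM].

**Corollary C.**

1. *If $M$ is a compact, connected, orientable, aspherical 4-manifold with boundary and is not contractible, then $\dim H_1(T(M);\mathbb Q)=\infty$.*
2. *Let $M$ be as in Theorem A. Suppose that the image of $\pi_0\mathrm{Homeo}(M)$ in $\mathrm{Out}(\pi_1M)$ is finite, or that it is finitely presented and $\pi_1M$ is residually finite. Then $\pi_0\mathrm{Homeo}(M)$ is not finitely generated. This applies to the 4-torus.*

**Method.** Cha [C1] defines the Dax invariant without smoothness or genericity. He separates coincidences by their $\pi_1$-labels, discards the trivial label, and evaluates the Thom class of the diagonal on what remains. We apply this idea to the diagonals $y=cx$ in the square of the universal cover, and obtain Dax-type invariants $\tau_c$ of homeomorphisms for $c\ne1$. When these vanish, three diagonals have a triple linking number $\Theta$.

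This number is a topological relative of the theta invariants of [KT, Le, W]. Our examples are modelled on Watanabe's graph surgery. The main difficulty is an indeterminacy of $\Theta$ coming from centralizers, which need not be finitely generated. We identify it with a Hattori–Stallings trace and remove it by a Frobenius argument of the kind used by Zalesskii and Bass [Ba].

## 2. Preliminaries

Let $M$ be closed, connected, oriented and aspherical, of dimension $d\ge4$. Let $X$ be its universal cover and $\pi=\pi_1M$, a torsion-free group. Write $Z(c)$ for the centralizer of $c\in\pi$.

Cochains are rational Alexander–Spanier cochains [Sp, Ch. 6]. They pull back under continuous maps, have supports, and can be cut off by arbitrary functions. The cup product is associative, satisfies the Leibniz rule, and vanishes on cochains with disjoint supports. Cohomology relative to a closed set is computed by the cochains vanishing on it, and also by those vanishing near it. We identify invariant cochains with cochains on the quotient. The symbol $\int$ evaluates a compactly supported top-degree cocycle on the fundamental class.

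Let $G$ be the group of homeomorphisms of $X$ commuting with $\pi$. Put $B=S^{d-3}$ and fix a closed disc $B_0\subset B$. By clutching, an element $f\in\pi_{d-4}G$ gives a bundle $E\to B$ with fibre $X$. It carries a $\pi$-action and is trivialized over $B_0$. Since $X$ is contractible, there is an equivariant map $q:E\to X$ equal to the projection over $B_0$, unique up to homotopy.

Put $W=E\times_BE$, an oriented manifold of dimension $3d-3$. We also write $q$ for the induced map $W\to X^2$. Let $L\subset W$ and $\Delta\subset X^2$ be the diagonals. The group $\pi$ acts diagonally on $W$ and $X^2$. A subscript $c$ on a set or cochain denotes its translate under $(x,y)\mapsto(x,cy)$.

Call a subset of $W$ or $X^2$ *bounded* if it is relatively compact modulo $\pi$. We will use the following fact.

> **(1)** If $A$ is bounded, then $A\cap A_c$ is relatively compact modulo $Z(c)$, and is empty for $c$ outside finitely many conjugacy classes.

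Indeed, $A\subset\pi\cdot(Q\times Q)$ with $Q$ compact. If $(x,y)\in A\cap A_c$ and $x,y\in wQ$, then $w^{-1}cw$ lies in a fixed finite set.

Fix an equivariant strong deformation retraction $H_s$ of $X^2$ onto $\Delta$. The *track* of $A$ is $\bigcup_sH_s(A)$. Tracks of bounded sets are bounded. Given a subgroup $Z\subset\pi$, call a closed $Z$-invariant subset of $X^2$ *thin* if it misses $\Delta$ and its intersection with each bounded set is relatively compact modulo $Z$. A thin set misses a $\pi$-invariant neighbourhood of $\Delta$.

**Lemma 1.**

(a) *The complex of $\pi$-invariant cochains on $W-L$ with bounded support is acyclic.*

(b) *Let $\theta$ be a $Z$-invariant cocycle on $X^2$ whose support misses $\Delta$. Then $\theta$ has a $Z$-invariant primitive that vanishes near $\Delta$, and near any prescribed closed $Z$-invariant set whose track misses $\operatorname{supp}\theta$. If $\theta$ has thin support, the primitive can be chosen with thin support.*

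*Proof.* (a) The cohomology of this complex is the third term in a long exact sequence with the map
$$H^*(W/\pi,(W-L)/\pi)\to H^*_{\rm cpt}(W/\pi).$$
This map is Poincaré dual to $H_*(L/\pi)\to H_*(W/\pi)$, which is an isomorphism because $X$ is contractible.

(b) Let $T$ be the set of $z$ with $H_s(z)\in\operatorname{supp}\theta$ for some $s$. It is closed and misses $\Delta$. For a closed invariant set $A$ missing $T$, the inclusion $(X^2,A)\to(X^2,X^2-\operatorname{supp}\theta)$ is equivariantly homotopic to a map into $\Delta$. So $\theta$ has an invariant primitive vanishing on $A$. Take $A$ to be the complement of a small neighbourhood of $T$. If $\operatorname{supp}\theta$ is thin, so are $T$ and its small closed neighbourhoods. ∎

The same proofs work over $B_0$ and after taking a product with an interval $I$. Hence the corresponding complexes relative to $B_0$ and to $\partial I$ are also acyclic.

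## 3. The invariants

### Thom pairs

A *Thom pair* consists of a $\pi$-invariant $d$-cocycle $u$ on $X^2$ and a $\pi$-invariant cochain $\psi$ on $X^2-\Delta$, with $\delta\psi=-u$, which together represent the Thom class of $\Delta/\pi$. We require both to be supported in a closed, bounded, invariant neighbourhood $N$ of $\Delta$ whose translates $N_c$ are pairwise disjoint.

Let $\chi$ be an invariant function equal to $0$ near $\Delta$ and to $1$ outside a small neighbourhood of $\Delta$. *Shrinking* is the replacement
$$(u,\psi)\mapsto(u+\delta(\chi\psi),\ \psi-\chi\psi).$$
It makes $N$ as small as we wish. Applied to any representative of the Thom class, it shows that Thom pairs exist.

### The first-order invariant

By Lemma 1(a), there is a $\pi$-invariant $(d-1)$-cochain $a$ on $W-L$, with bounded support, such that
$$\delta a=-q^*u,\qquad a=\psi\ \text{ over }B_0 .$$
For $c\neq1$ it is closed near $L_c$. Its restriction to $L_c/Z(c)$, relative to the part over $B_0$, defines a class
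$$\tau_c(f)\in H^{d-1}_{\rm cpt}\big(X/Z(c)\times(B-B_0)\big)=H^2_{\rm cpt}(X/Z(c)).$$
By (1), only finitely many conjugacy classes $c$ contribute.

Fix a nontrivial normal subgroup $\pi'\subset\pi$. We take $\pi'=\pi$ except in the proof of Corollary C. Put $S=\pi'-\{1\}$, $L_S=\bigcup_{c\in S}L_c$ and $\tau_S=(\tau_c)_{c\in S}$.

Suppose that $\tau_S(f)=0$. After subtracting a coboundary, we may and do require that **$a$ vanishes near $L_S$**.

### The triple linking number

Let $k\in S$, let $h=k^b$ with $b\ge2$, and put $Z=Z(k)\subset Z(h)$. By (1), $N_k$ and $N_{k^{-1}}$ are thin. Lemma 1(b) gives $Z$-invariant cochains on $X^2$ with
$$\delta\alpha=u,\qquad\delta\beta=u_k,\qquad\delta\gamma=u_h,$$
such that $\beta$ and $\alpha_{k^{-1}}$ have thin support and $\gamma$ vanishes near $\Delta$.

When we shrink, we add $\chi\psi,(\chi\psi)_k,(\chi\psi)_h$ to $\alpha,\beta,\gamma$, and subtract $q^*(\chi\psi)$ from $a$. Thus we may and do require that $\operatorname{supp}\beta$ misses $N$ and $\operatorname{supp}\alpha$ misses $N_k$. Then $\alpha\beta$ is closed.

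The cochains
$$\hat\alpha=q^*\alpha+a,\qquad\hat\beta=q^*\beta+a_k,\qquad\hat\gamma=q^*\gamma+a_h$$
are cocycles on the complements of $L$, $L_k$ and $L_h$ respectively. The connecting homomorphisms send them to the Thom classes of these diagonals, up to a universal sign, as one sees over $B_0$. Put
$$\xi=\hat\alpha\hat\beta-q^*(\alpha\beta)=a\cdot q^*\beta+a\,a_k+q^*\alpha\cdot a_k .$$
This cocycle vanishes near $L\cup L_k\cup L_h$. By thinness and (1), its support is compact modulo $Z$. Define
$$\Theta_{k,h}=\int_{(W-L-L_k-L_h)/Z}\xi\,\hat\gamma .$$
Further shrinking changes neither $\xi$ nor $\hat\gamma$.

### Dependence on choices

Let $c\ne1$ and $e\in Z(c)-\{1,c\}$. Sum $u_{e'}$ over the $Z(c)$-conjugates $e'$ of $e$, and choose a $Z(c)$-invariant primitive of the sum that vanishes near $\Delta$. Its restriction to $\Delta_c\cong X$ defines
$$\kappa(c,e)\in H^{d-1}(X/Z(c)).$$
Equivalently, let $P_s$ be a $Z(c)$-equivariant homotopy from $\mathrm{id}_X$ to $c$. Up to a universal sign, $\kappa(c,e)$ is the pullback of $\sum u_{e'}$ to $X/Z(c)\times(I,\partial I)$ under $(x,s)\mapsto(x,P_sx)$. It is a one-parameter fixed point class (compare [GN]) and is independent of choices.

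**Proposition 2.** *The classes $\tau_c(f)$ are independent of choices. Fix finitely many pairs $(k,h)$ and two sets of choices, each using the same $q,u,\psi,a$ for all the pairs. Then there are classes $\zeta_c\in H^1_{\rm cpt}(X/Z(c))$ such that, for each pair, the two values of $\Theta_{k,h}$ differ by*
$$\pm\int\zeta_k\,\kappa(k,h)\ \pm\int\zeta_h\,\kappa(h,k)\ \pm\int\zeta_{k^{-1}h}\,\kappa(k^{-1}h,k^{-1}).\tag{2}$$
*The signs depend only on $d$.*

*Proof.* After shrinking, the two Thom pairs are the ends of a Thom pair on $X^2\times I$. Extend $q$ over $I$. Extend $\alpha,\beta,\gamma$ by Lemma 1(b), shrink again, and extend $a$ by Lemma 1(a). The extension of $a$ alone shows that $\tau_c$ is well defined. If the extension vanishes near $L_S\times I$, then $\xi\hat\gamma$ extends as a compactly supported cocycle, and the two values of $\Theta$ agree.

The obstruction to arranging this lies in $H^{d-1}_{\rm cpt}(L_S/\pi\times I)$, taken relative to $\partial I$ and $B_0$. This group is $\bigoplus_{[c]\subset S}H^1_{\rm cpt}(X/Z(c))$. We can cancel the obstruction by replacing $a$ with $a+\delta\rho$ at one end. Here $\rho$ is an invariant $(d-2)$-cochain on $W$ with bounded support. It vanishes near $L$ and over $B_0$, is closed near $L_S$, and restricts on $L_c$ to a suitable class $\zeta_c\times[B]$.

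To compute the effect of this replacement, change $a_h$, $a$ and $a_k$ in turn.

Changing $a_h$ adds $\pm\delta(\xi\rho_h)$ to the integrand, which has no effect.

Changing $a$ adds $\delta(\rho\hat\beta\hat\gamma)$. The support of $\rho\hat\beta$ is relatively compact in $W/Z$ and avoids $L$. By Stokes' theorem and the Thom isomorphism, $\Theta$ changes by
$$\pm\int_{L_k/Z}\rho\cdot q^*\gamma\ \pm\int_{L_h/Z}\rho\cdot q^*\beta .$$
The first integral is the first term of (2). For the second, sum the diagonal translates of $\beta$ over $Z(h)/Z$. The sum is locally finite by thinness, and it is a primitive of the kind that defines $\kappa(h,k)$. This gives the second term of (2).

Changing $a_k$ similarly gives integrals over $L$ and $L_h$. The first vanishes because $\hat\gamma=0$ near $L$. After translation by $k^{-1}$, the second is the integral just computed, with $(h,k)$ replaced by $(k^{-1}h,k^{-1})$. ∎

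## 4. Removing the indeterminacy

**Lemma 3.** *If $Z(c)$ has infinite index in $\pi$ and a positive power of $e$ lies in $\langle c\rangle$, then $\kappa(c,e)=0$.*

*Proof.* Put $Z=Z(c)$ and $Y=X/Z$. Since $Y$ is noncompact, $H_d(\,\cdot\,;\mathbb Q)$ vanishes on all subgroups of $Z$.

*Step 1: reduction to a separating hypersurface.* A class in $H_{d-1}(Y;\mathbb Z)$ is dual to a map $Y\to S^1$ that is constant outside a compact set. By topological transversality [KS, FQ], the class is represented by a closed bicollared hypersurface $F$, the preimage of a point. Let $\phi:Z\to\mathbb Z$ be the induced homomorphism. Then $F$ lifts to $X/\ker\phi$.

If $\phi(c)\ne0$, then $[F]$ is rationally nonzero, so $H_{d-1}(\ker\phi;\mathbb Q)\neq0$. The subgroup $\ker\phi\times\langle c\rangle$ then has nonzero $H_d$, a contradiction. Hence $\phi(c)=\phi(e)=0$.

On $X/\ker\phi$ the map to $S^1$ lifts to $\mathbb R$, and $F$ is the image of finitely many compact level sets. The conjugacy class of $e$ splits into $\ker\phi$-classes. The rest of the proof uses only that $c$ is central in $Z$. So we may replace $Z$ by $\ker\phi$ and assume that $Y=Y_+\cup_FY_-$.

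*Step 2: a trace formula.* Let $R=\mathbb Z[Z][(c-1)^{-1}]$. For $A\subset Y$, let $C(A)$ be the singular chain complex with local coefficients in $R$. The homotopy $P_s$ gives a chain homotopy $P$ from $1$ to $c$. So $Q=(c-1)^{-1}P$ contracts $C(Y)$, and Mayer–Vietoris gives
$$C(F)\simeq C(Y_+)\oplus C(Y_-).$$
Up to sign, the projection $\Pi$ of $C(F)$ onto the second summand is the composite
$$C(F)\to C(Y_-)\xrightarrow{\,Q\,}C_{*+1}(Y,Y_-)\simeq C_{*+1}(Y_+,F)\xrightarrow{\,\partial\,}C(F).$$
That is, $\Pi$ pushes a chain $w$ off $F$ to a chain $w^-$ in $Y_-$, and intersects $Qw^-$ with $F$.

Let $I_Y(v,w)=\sum_{y\in Z}u_y(v\times w)\,y$ be the equivariant intersection pairing, formed with an integral singular Thom cocycle. Define $I_F$ likewise. In the bicollar, the Thom class of the diagonal of $Y$ is the product of those of $F$ and $\mathbb R$. Therefore, as pairings on $C(F)$ up to chain homotopy,
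$$I_Y(v,Qw^-)=\pm I_F(v,\Pi w).$$

Evaluate both sides on the diagonal image of $[F]$, with values in $R/[R,R]$. The pairing $I_F$ and this diagonal class are the evaluation and coevaluation for Poincaré duality on $F$. So the right side gives, up to sign, the alternating Hattori–Stallings trace $r$ of $\Pi$. This is the Lefschetz trace formula [DP]. The left side gives $(c-1)^{-1}$ times the labelled count defining $\kappa$. Thus
$$s:=(c-1)r=\sum_{[y]}n_y[y],\qquad n_e=\pm\langle\kappa(c,e),[F]\rangle,$$
where the sum is a finite integer combination of conjugacy classes of $Z$.

*Step 3: Frobenius.* The complex $C(Y_-)$ is a homotopy retract of a finite free complex. So it is equivalent to a finite complex of finitely generated projective modules [Ra]. Hence $r$ is an alternating sum of traces of idempotent matrices.

For a prime $p$, the $p$-th power map is well defined and additive on $R/([R,R]+pR)$, and $\operatorname{tr}(A)^p=\operatorname{tr}(A^p)$ there [Ba]. Thus $r^p=r$, and
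$$(1+c+\dots+c^{p-1})\,s\equiv\sum n_y[y^p]\pmod p.\tag{3}$$

The group $R/[R,R]$ is the free abelian group on conjugacy classes, localized at $c-1$. Project to the summand spanned by the classes $[y]$ with $y^n=c^m$ for some $n>0$. This projection commutes with $p$-th powers. On these classes $\nu(y)=m/n$ is well defined, and $\nu(cy)=\nu(y)+1$. So $c$ permutes them freely, and (3) holds on this summand before localization.

The right side of (3) has a bounded number of terms. If the coefficients of $s$ on some $\langle c\rangle$-orbit had nonzero sum, the left side would have at least $p-O(1)$ terms for large $p$. So $s$ is divisible by $c-1$, and the projection of $r$ is a finite integer combination $\sum r_y[y]$.

This combination is congruent to $\sum r_y[y^p]$ modulo every prime $p$. Suppose it has a term with $\nu(y)\ne0$. Choose such a term with $|\nu(y)|$ minimal, and a prime $p\nmid r_y$. Since $p$-th powers multiply $\nu$ by $p$, the congruence fails at $[y]$. Hence only $\nu(y)=0$ occurs, which means $y=1$. So the projection of $s$ is a multiple of $[c]-[1]$, and $n_e=0$. ∎

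Call $g\ne1$ *good* if it is of one of two types.

- **Type I.** $Z(g^n)$ has infinite index for all $n\ne0$.
- **Type II.** $Z(g^n)$ is the same finite-index subgroup for all $n\neq0$. Moreover there is a class $\kappa_0$ such that, for $m>0$, $\kappa(g^m,g^n)$ equals $\kappa_0$ if $0<n<m$ and vanishes if $n<0$ or $n>m$.

**Lemma 4.** *Every nontrivial element has a good power.*

*Proof.* If the element is not of type I, choose a power $g$ whose centralizer $Z$ has least index. Then $Z(g^n)=Z$ for all $n\ne0$. Extend the homotopy $P_s$ from $\mathrm{id}$ to $g$ over all real $s$ by $P_{s+1}=gP_s$. Since $X/Z$ is compact and $g$ is central in $Z$, there is an integer $\ell$ such that $P_s$ has no fixed point for $|s|\ge\ell$.

The equation $P_sx=g^nx$ is equivalent to $P_{s-n}x=x$. So $\kappa(g^m,g^n)$ is the pullback of the Thom class of $\Delta$ over the interval $[-n,m-n]$. Hence $g^\ell$ is of type II, with $\kappa_0$ the pullback over $[-\ell,\ell]$. ∎

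For good $g\in S$ and $b\ge2$, put
$$\Lambda_{g,b}=\begin{cases}\Theta_{g,g^{2b}}&\text{in type I},\\ \Theta_{g,g^{2b}}-\Theta_{g^2,g^{2b}}&\text{in type II},\end{cases}$$
where both terms use the same $q,u,\psi,a$.

**Proposition 5.** *The map $\tau_S$ is a homomorphism on $\pi_{d-4}G$, and $\Lambda_{g,b}:\ker\tau_S\to\mathbb Q$ is a well-defined homomorphism. If an orientation-preserving homeomorphism $\varphi$ of $X$ normalizes $\pi$ and $\pi'$, then conjugation by $\varphi$ preserves $\ker\tau_S$, and*
$$\Lambda_{\varphi g\varphi^{-1},b}(\varphi f\varphi^{-1})=\Lambda_{g,b}(f).$$

*Proof.* In type I, (2) vanishes by Lemma 3. In type II, only the middle term of (2) survives, and it is the same for $k=g$ and $k=g^2$. So $\Lambda_{g,b}$ is independent of choices.

The group law corresponds to gluing bundles over $B_0$. The choices glue, and $\xi=0$ over $B_0$. Also $G$ acts trivially on $H^*_{\rm cpt}(X/Z(c))$, since its elements are $\pi$-equivariantly homotopic to the identity. This proves additivity. For the last assertion, transport all choices by $\varphi$. ∎

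## 5. The examples

### A bundle with a nonzero triple product

Let $V=(S^1\times D^{d-1})\,\natural\,(S^{d-2}\times D^2)\,\natural\,(S^{d-2}\times D^2)$. Let $\eta_0,\eta_1,\eta_2\in H^*(V)$ be the classes dual to its three core spheres.

**Lemma 6.** *There is a bundle $V'\to B$ with structure group $\mathrm{Diff}_\partial(V)$, trivialized over $B_0$, with the following property. Let $\bar V$ be the union of $V'$ and $V\times B$ along $\partial V\times B\cup V\times B_0$. Then the $\eta_i$ extend from $V\times B$ to $\bar V$, and*
$$\langle\eta_0\eta_1\eta_2,\,[V']-[V\times B]\rangle=\pm1 .$$

*Proof.* Let $J=S^1\times D^{d-2}$, with interior points $p_1,p_2$. Then $J-p_1\simeq S^1\vee S^{d-2}$. Choose a smooth map $\sigma:I^{d-2}\to\operatorname{int}J-p_1$, equal to $p_2$ near the boundary, that represents the attaching map of the top cell of $S^1\times S^{d-2}$.

Over $z\in I^{d-2}$, remove from $J$ small open balls about $p_1$ and $\sigma(z)$. Trivialize the moving boundary sphere $\Sigma$ by translation. Write $I^{d-2}=I\times I^{d-3}$ and regard the result as a bundle over $I^{d-3}$. Its fibre is $(J-\text{two balls})\times I\cong V$. It is trivialized along $\partial V$ and over $\partial I^{d-3}$. Adding $V\times B_0$ gives $V'$.

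Map $V'$ and $V\times B$ to $J-p_1$ by projecting and collapsing $\Sigma$ to its centre. The two maps agree on the gluing locus except on $\Sigma\times I^{d-2}$, where they are $\sigma(z)$ and $p_2$. In $S^1\times S^{d-2}$, the top cell gives a homotopy between these. Inserting it in a collar gives a map $\bar V\to S^1\times S^{d-2}$. This extends $\eta_0$ and $\eta_1$. Their product is dual to the preimage of the centre of the top cell, which is a copy of $\Sigma$.

For $\eta_2$, pull back the generator of $H^{d-2}(S^1\times\mathbb R^{d-2}-0)$ by $x-\sigma(z)$ on $V'$, and by $x-p_2$ on $V\times B$. These maps agree on the gluing locus except along the other two boundary components. There the difference class is the linking number of $\sigma$ with a point of the component. It vanishes because $\sigma$ is null-homologous in $\operatorname{int}J$ minus the ball about $p_1$. So $\eta_2$ extends, and $\langle\eta_2,\Sigma\rangle=\pm1$. ∎

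It follows that $H^j(\bar V)\to H^j(V\times B)$ is onto for all $j$. It is injective for $j\le d-2$, because $H^j(\bar V,V\times B)\cong H_{2d-3-j}(V)=0$ in that range.

### The embedding

In $\mathbb R^d=\mathbb R^{d-2}\times\mathbb R\times\mathbb R$, with coordinates $(v_0,v_1,v_2)$, take the Borromean rings
$$\ell_i=\{v_i=0,\ |v_{i+1}|^2/4+|v_{i+2}|^2=1\},\qquad i\in\mathbb Z/3 .$$
They have dimensions $1,d-2,d-2$. The flat disc bounded by $\ell_i$ misses $\ell_{i+1}$, so the pairwise linking numbers vanish. This disc meets $\ell_{i+2}$ in a sphere. Tubing it along a hemisphere in $\ell_{i+2}$ gives a Seifert chain for $\ell_i$ that misses the other rings. The new tube misses the Seifert chain for $\ell_{i+1}$. So the three chains have a single transverse triple point, the origin.

Fix a good element $g$ and an embedded $S^1\times D^{d-1}\subset M$ whose core represents $g$. This exists by general position and orientability [KS, FQ]. Let $D\subset X$ be the $g$-invariant lift of its interior. Identify $D$ with $\mathbb R\times\operatorname{int}D^{d-1}$, so that $g$ adds $1$ to the first coordinate $x_1$.

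Fix $b\ge2$. Place the rings in a small ball in $D/\langle g\rangle$, thicken them, and join them by two bands that avoid the Seifert chains. This embeds $V$. Wind the bands so that, for suitable lifts to $D$ of the ball and of $V$,
$$\ell_0\subset V,\qquad \ell_1\subset gV,\qquad \ell_2\subset g^{2b}V .$$
Inserting $V'$ defines $f_b\in\pi_{d-4}\mathrm{Diff}_\partial(S^1\times D^{d-1})$. We also write $f_b\in\pi_{d-4}G$ for its lift supported on the translates of $V$.

For the corresponding bundle $E$, choose $q$ to send $V'$ into $D$ and to be the projection outside the translates of $V'$. Put $W_D=q^{-1}(D^2)$. In the rest of this section and the next, an integer subscript $j$ stands for $g^j$.

### The local triple linking number

Let $V^+$ be $V$ with a small outer collar. Choose a $g$-invariant cocycle $\omega$ on $D^2-\Delta$ that represents the linking class and is supported in $|x_1-y_1|<\frac14$. To get one, pull back under $y-x$ a cocycle supported near a ray perpendicular to the $x_1$-axis.

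For $j\ne0$, the restriction of $\omega$ to $V^+\times g^jV^+$ defines a class in $H^{d-1}(V\times V,\Delta)$. This group injects into $H^{d-1}(V\times V)$, where the class is given by linking numbers of cores. So the class is zero. Only finitely many of these restrictions are nonzero cochains. After a change by a coboundary, compactly supported modulo $g$, we may assume that $\omega$ vanishes near $V^+\times g^jV^+$ and near $\Delta_j$ for all $j\ne0$.

**Lemma 7.** *There is a $g$-invariant cocycle $\Omega$ on $W_D-L$ that equals $\omega$ over $B_0$, equals $q^*\omega$ outside a set compact modulo $g$, and vanishes near $L_j$ for all $j\neq0$. For distinct $0,n,m$, the number*
$$\mu(n,m)=\int_{W_D/\langle g\rangle}\Omega\,\Omega_n\,\Omega_m$$
*is zero unless $\{0,n,m\}$ is a translate of $\pm\{0,1,2b\}$. Moreover $\mu(1,2b)=\mu(-1,-2b)=\pm1$.*

*Proof.* Put $K=D-\bigcup_jg^jV^+$ and $K_j=K\cup\partial(g^jV^+)$, and let $\bar K$ be the closure of $K$ in $D$. Call the subbundle of $W_D$ with fibre $V^+\times g^jV^+$ the *$j$-th block*. We work modulo $g$.

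*Construction.* Set $\Omega=0$ on the blocks with $j\ne0$. Set $\Omega=\omega$ over $B_0$, and also where one point lies in $\bar K$ and the other lies outside the translates of $\operatorname{int}V'$. Set $\Omega=q^*\omega$ outside a large compact set. These prescriptions are compatible. It remains to extend over $V'\times\bar K$, over its mirror image $\bar K\times V'$, and then over the $0$-th block.

The first obstruction lies in $H^d_{\rm cpt}((\bar V,V\times B)\times K_0)$. By the surjectivity noted after Lemma 6, this group injects into $H^d_{\rm cpt}(\bar V\times K_0)$. The image is the obstruction for the problem in which the prescription on $V\times B$ is dropped. That obstruction is unchanged when $q:\bar V\to D$ is contracted linearly to a point $x_*\in V$. For the constant map, $\omega(x_*,\cdot)$ is a solution. So the first obstruction vanishes. The same argument treats the mirror image.

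By excision in the base, the obstruction on the $0$-th block lies in $H^3(V^2-\Delta,\partial(V^2)-\Delta)$. In the Thom exact sequence, this group lies between
$$H^3(V^2,\partial(V^2))=H_{2d-3}(V^2)=0\quad\text{and}\quad H^{4-d}(V,\partial V)=0 .$$
So $\Omega$ exists.

*Localization.* The triple product extends by zero over the diagonals. It has compact support, since far out its factors have disjoint supports. It vanishes on every block, since at least two factors vanish there.

The corresponding integral for the trivial bundle is zero, because its integrand is pulled back from a manifold of dimension $2d<3d-3$. Subtracting it, we see that $\mu(n,m)$ is the sum of
$$\mu'(n,m)=\big\langle\Omega\,\Omega_n\,\Omega_m,\ ([V']-[V\times B])\times[K]\big\rangle$$
and a mirror term.

*Evaluation.* On $\bar V\times\bar K$, let $q$ contract linearly to $x_*$ as the second coordinate goes to infinity, and change the $\Omega_j$ accordingly. This does not change $\mu'$, because the three factors have disjoint supports in that region. Now $\Omega_j-\omega_j(x_*,\cdot)$ defines a class of degree $d-1$ in $H^*(\bar V)\otimes H^*_{\rm cpt}(K_j)$.

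Since $H^0_{\rm cpt}(K_j)=0$, only degrees at most $d-2$ occur in the first factor. So the class is determined by its restriction to $V\times B$. It therefore equals
$$\sum_{i=0}^2\eta_i\times s_{ij},$$
where $s_{ij}$ is dual to a compact Seifert chain for the $i$-th core of $g^jV$ that avoids the other translates of $V^+$.

Terms of the triple product that contain a factor $\omega_j(x_*,\cdot)$ have degree at most $2d-4$ in $\bar V$, so they contribute nothing. Hence
$$\mu'(n,m)=\sum_{i,i',i''}\pm\big\langle\eta_i\eta_{i'}\eta_{i''},[V']-[V\times B]\big\rangle\int_Ks_{i0}\,s_{i'n}\,s_{i''m}.$$

Different Seifert chains change $s_{ij}$ by coboundaries of classes on $\partial\bar K$. This does not affect the last integral, since the product of the other two factors vanishes on $\partial\bar K$. So we may use the chains inside the small balls. The integral is then $\pm1$ if the three cores form one lift of the Borromean rings, and zero otherwise. By Lemma 6, $\mu'(n,m)=\pm1$ if $\{0,n,m\}$ is a translate of $\{0,1,2b\}$, and $\mu'(n,m)=0$ otherwise.

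Interchanging $x$ and $y$ turns the mirror term into the same computation for $(-n,-m)$. It multiplies the orientation, and each of the three linking classes, by $(-1)^d$. The total sign is $+1$, so
$$\mu(n,m)=\mu'(n,m)+\mu'(-n,-m).$$
Since $2b\geq4$, the set $\{0,1,2b\}$ is not a translate of its negative. The lemma follows. ∎

## 6. The computation in $M$

**Proposition 8.** *We have $\tau_c(f_b)=0$ for all $c\ne1$. Moreover $\Lambda_{g,b'}(f_b)\ne0$ if and only if $b'=b$.*

*Proof.* Take $N$ so small that it misses $D\times cD$ for $c\notin\langle g\rangle$, and meets $D^2$ only where $|x_1-y_1|<\frac14$. The pairs $(0,\omega)$ and $(u,\psi)$ both represent the Thom class on $D^2$. After changing $\omega$ by a coboundary supported very near $\Delta$, we may therefore write $\omega=\lambda+\psi$. Here $\lambda$ is $g$-invariant, is defined on all of $D^2$, and satisfies $\delta\lambda=u$. Apply Lemma 7 to this $\omega$.

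Define $a=\Omega-q^*\lambda$ on $W_D$. Extend it invariantly to the diagonal translates of $W_D$, and by $q^*\psi$ elsewhere. It satisfies the conditions of Section 3 and vanishes near every $L_c$ with $c\ne1$. So $\tau_c(f_b)=0$.

Let $k\in\{g,g^2\}$ and $h=k^t$ with $t\ge2$. We claim that, for this $a$,
$$\Theta_{k,h}=\sum_{n:\ g^n\text{ is conjugate to }k}\mu(n,nt).\tag{4}$$

Call the sets $q^{-1}(cD\times c'D)$ *boxes*. Outside the boxes that meet $L$ or $L_k$, we have $\xi=q^*(\psi\beta+\psi\psi_k+\alpha\psi_k)=0$. By compactness, only finitely many $Z(k)$-orbits of boxes contribute. We shrink finitely many times below, adding $\chi\psi$ to $\lambda$ each time. In particular, we may assume that the supports of the finitely many translates $\lambda_j$, $j\ne0$, that occur all miss $N$.

We first prove a vanishing statement. Let $H$ be a subgroup of $\langle g\rangle$. Let $\theta$ be an $H$-invariant $(d-1)$-cocycle on $D^2$ whose support misses $N$. Suppose that its support meets every strip
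$$\{(x,y)\in C\times C:\ |x_1-y_1|\le r\},\qquad C=\mathbb R\times(\text{closed ball})\subset D,$$
in a set compact modulo $H$. Then
$$\int_{W_D/H}a\cdot q^*\theta\cdot\hat\gamma=0.\tag{5}$$
Indeed, choose a strip so large that $a=q^*\psi$ outside the preimage of a smaller strip. The strip properly deformation retracts to its diagonal. So on the strip $\theta=\delta\vartheta$, where $\vartheta$ is compactly supported modulo $H$ and vanishes near $\Delta$. Shrink until $N$ misses $\operatorname{supp}\vartheta$, which does not change $a\cdot q^*\theta$. Up to sign, the integrand is now the coboundary of the compactly supported cochain $a\cdot q^*\vartheta\cdot\hat\gamma$. This proves (5). The same argument applies in translated boxes, and with the roles of $L$ and $L_k$ exchanged.

On a box that meets $L$ but not $L_k$, the cochain $\beta$ is closed and $\xi=a\cdot q^*\beta$. By thinness and (5), this box contributes zero. The same holds for a box that meets $L_k$ but not $L$.

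A box that meets both is $q^{-1}(cD\times cD)$ with $c^{-1}kc=g^n$. For each $n$ with $g^n$ conjugate to $k$, there is exactly one $Z(k)$-orbit of such boxes, and the stabilizer is $c\langle g\rangle c^{-1}$. Translate the box to $W_D$ and put $m=nt$.

By (5) we may replace $\beta$ by $\lambda_n$, and $\alpha$ by $\lambda$. We may also replace $\gamma$ by $\lambda_m$, since $H^{d-1}(D^2/\langle g\rangle)=0$. The contribution becomes
$$\int\big(\Omega\,\Omega_n-q^*(\lambda\lambda_n)\big)\,\Omega_m .$$
Here $\lambda\lambda_n$ is a compactly supported cocycle on the $2d$-manifold $(D^2-\Delta_m)/\langle g\rangle\simeq S^1\times S^{d-1}$. For this manifold $H^{2d-2}_{\rm cpt}\cong H_2=0$. So the second term integrates to zero, and (4) follows.

By Lemma 7, $\mu(n,nt)$ vanishes unless $n=\pm1$ and $t=2b$, and these two values are equal. So $\Theta_{g,g^{2b'}}$ is $\pm1$ or $\pm2$ if $b'=b$, and is zero otherwise. In type II, $g$ has finitely many conjugates, so $g^{\pm1}$ is not conjugate to $g^2$. Hence $\Theta_{g^2,g^{2b'}}=0$ in that case. ∎

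## 7. Proofs of the main results

The group $G$ is a covering group of the group of homeomorphisms of $M$ homotopic to the identity. The kernel is the centre of $\pi$, an abelian group of rank at most $d$.

**Proof of Theorem B.** By Propositions 5 and 8, the $f_b$ are linearly independent in $\pi_{d-4}G$. For $d\ge5$, this group injects into $\pi_{d-4}\mathrm{Homeo}(M)$. ∎

**Proof of Theorem A.** The $f_b$ commute, since they can be isotoped to have disjoint supports. By Propositions 5 and 8, they freely generate an abelian subgroup of $\pi_0G$. The kernel of $\pi_0G\to T(M)$ is central of finite rank. After discarding finitely many $f_b$, we obtain $\mathbb Z^\infty\subset T(M)$.

Let $\mathbb Z^\infty\subset\Gamma\subset T(M)$, and let $\tilde\Gamma\subset\pi_0G$ be the preimage of $\Gamma$. It suffices to show that $H_1(\tilde\Gamma;\mathbb Q)$ is infinite-dimensional.

Put $\Gamma_0=\tilde\Gamma\cap\ker\tau_S$. The quotient $\tilde\Gamma/\Gamma_0$ is abelian. If it has infinite rank, we are done. Otherwise the first term of the exact sequence
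$$H_2(\tilde\Gamma/\Gamma_0;\mathbb Q)\to(\Gamma_0/[\tilde\Gamma,\Gamma_0])\otimes\mathbb Q\to H_1(\tilde\Gamma;\mathbb Q)$$
is finite-dimensional. The $\Lambda_{g,b}$ are invariant under conjugation by $G$. So they give infinitely many independent functionals on the middle term, and the last term is infinite-dimensional. ∎

**Proof of Corollary C.** (1) By Davis's reflection trick [Da, Ch. 11], $M$ embeds as a retract in a closed aspherical 4-manifold $M'$. Passing to the orientation cover if necessary, we may take $M'$ orientable. By Lemma 4, we can choose the good element in $\pi_1M$, and so place $S^1\times D^3$ in $M$. Apply Theorem A to the image of $T(M)\to T(M')$.

(2) If the image in $\mathrm{Out}(\pi)$ is finite, then $T(M)$ has finite index and Theorem A applies.

For the other case we first prove a finiteness statement: *for fixed $f\in\ker\tau_S$ and all large $b$, $\Lambda_{g,b}(f)=0$ for every good $g\in S$.* Fix $q,u,\psi,a$. Let $A$ be the closure of $N\cup q(\operatorname{supp}a)$, and let $A'$ be its track.

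By (1), $A'\cap A'_k=\emptyset$ for $k$ outside finitely many conjugacy classes. For such $k$, Lemma 1(b) lets us take $\beta=0$ near $A$ and $\alpha=0$ near $A_k$. Then $\xi=0$.

For each remaining class, fix a representative $k$ and primitives $\alpha,\beta$. The track of $q(\operatorname{supp}\xi)$ is compact modulo $Z(k)$, so it misses $N_{k^t}$ for large $t$. For such $t$ we can take $\gamma=0$ near $q(\operatorname{supp}\xi)$, which gives $\Theta_{k,k^t}=0$. This proves the statement.

Now suppose that $\pi_0\mathrm{Homeo}(M)$ is finitely generated. Then so is its orientation-preserving subgroup, whose image in $\mathrm{Out}(\pi)$ is finitely presented. So $T(M)$ is the normal closure of finitely many elements in that subgroup. Lift these elements to $\pi_0G$, and add finitely many elements that span the centre of $\pi$ rationally. Call the resulting finite set $\mathcal F$. A homomorphism from $\pi_0G$ to a rational vector space vanishes if it vanishes on all conjugates of $\mathcal F$ by lifts of orientation-preserving homeomorphisms.

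Only finitely many conjugacy classes $c$ have $\tau_c\ne0$ on $\mathcal F$. By residual finiteness, there is a characteristic subgroup $\pi'$ of finite index that misses them. For $S=\pi'-\{1\}$, we then have $\tau_S=0$ on all of $\pi_0G$.

Choose a good $g\in\pi'$. By the finiteness statement and Proposition 5, for large $b$ the homomorphism $\Lambda_{g,b}$ vanishes on all these conjugates of $\mathcal F$. So it vanishes identically, contradicting Proposition 8.

For the 4-torus, the image in $\mathrm{Out}(\mathbb Z^4)$ is $GL_4(\mathbb Z)$, which is finitely presented. ∎
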